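\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

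\begin{document}

\title[Smooth K3 bundles]{A rational obstruction to smoothing\\ bundles of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vertical characteristic classes of a smooth K3 bundle over a closed oriented surface satisfy $p_1+2e=0$, provided that the monodromy on cohomology is trivial. We deduce which cubic forms and Pontryagin classes occur, up to multiples, for smooth and for topological K3 bundles over the $2$-sphere. As applications, the cokernel of $\pi_1\Diff(K3)\to\pi_1\Homeo(K3)$ has rank at least $22$, and the tautological ring of the K3 manifold has Krull dimension at most one.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be the smooth $4$-manifold underlying a complex K3 surface. Complex geometry and the global Torelli theorem provide many smooth bundles with fibre $X$. They have been used to find non-zero characteristic classes \cite{GKT} and to show that $\pi_1\Diff(X)$ has infinite rank \cite{BarK3}. Less is known about the constraints that \emph{every} smooth bundle must satisfy. Baraglia and Konno \cite{BK} proved that $\pi_1\Diff(X)\to\pi_1\Homeo(X)$ is not surjective. Their obstruction has order two, so it leaves open whether this map is rationally surjective, that is, whether every topological K3 bundle over $S^2$ has a smoothable multiple. For fibres with definite intersection form, Baraglia \cite{BarDef} obtained rational constraints from gauge theory, but his argument needs definiteness.

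In this paper we answer this question in the negative. Let $e$ and $p_1$ be the Euler and Pontryagin classes of the vertical tangent bundle. Our first main result (Theorem~\ref{th:main}) is the relation
$$
p_1+2e=0
$$
on the total space of any smooth K3 bundle over a closed oriented surface with trivial monodromy on $H^2(X,\IZ)$. For a family of complex surfaces it follows from $p_1+2e=c_1^2$, but here no fibrewise structure is assumed. Our second main result (Theorem~\ref{th:class}) shows that over $S^2$ this is the only rational constraint on the cubic form and the Pontryagin class of a smooth bundle, and that topological bundles satisfy none. So the cokernel of the map above has rank at least $22$ (Corollary~\ref{cor:coker}).

The relation can be read as a family version of Seiberg--Witten simple type. He, Li and Wang \cite{HLW} recently proved the simple type conjecture using $SU(2)\times U(1)$ monopoles with two spinors and a circle action on their moduli space. We take from them the idea of using such equations. The circle action method itself goes back to Pidstrigach--Tyurin \cite{PT}, Feehan--Leness \cite{FL1,FL2} and Teleman \cite{Tel}. We use no statement of \cite{HLW}, since we need the analysis in families, and we claim no priority for the steps that make sense for a single manifold. We count the ends of a one-dimensional moduli space. Two devices let us do this without a gluing theorem: a compactification that forgets the bubble points, and a space of perturbations large enough to realize any homology between abelian solutions.

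In the last section we turn to the generalized Miller--Morita--Mumford classes. We show that the ring they generate has Krull dimension at most one (Corollary~\ref{cor:krull}). We do not decide whether this dimension is zero or one, and we do not compute the whole cokernel above.

\section{Preliminary results on K3 bundles}

\subsection{Marked bundles}
The lattice $\Lambda:=H^2(X,\IZ)$ is even and unimodular of signature $(3,19)$. We put $H:=\Lambda\otimes\IQ$. Unless stated otherwise, (co)homology has rational coefficients and base spaces are connected.

A bundle $\pi\colon\cX\to B$ with fibres $X_z\cong X$ is \emph{marked} if its monodromy on $\Lambda$ is trivial. We then identify $H^2(X_z,\IZ)$ with $\Lambda$. For a smooth bundle we set
$$
y:=p_1+2e\in H^4(\cX).
$$
This is the Pontryagin class of the bundle $\Lambda^+$ of vertical self-dual forms. It vanishes on the fibres, where $p_1=-48$ and $e=24$.

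\begin{lemma}\label{lem:LH}
For a smooth marked bundle, $H^*(\cX)$ is the free $H^*(B)$-module on $1$, on lifts of a basis of $H$, and on $e$. If $B$ is a surface, every element of $\Lambda$ has an integral lift.
\end{lemma}

\begin{proof}
In the Serre spectral sequence $H^4(X)$ survives, because $e$ restricts to a generator. Hence $0=d_3(h^2)=2\,d_3(h)\otimes h$ for $h\in H$, so $d_3(h)=0$ and the Leray--Hirsch theorem applies. Over a surface the integral $d_3$ vanishes for degree reasons.
\end{proof}

\subsection{Seiberg--Witten invariants of families}\label{ss:SW}
Until the end of Section~\ref{s:ends}, $B$ is a closed oriented surface and $\pi$ is smooth and marked. We fix fibrewise metrics. We also assume given a vertical spin structure, with spinor bundles $S^\pm$; this is no restriction, as we shall see in Theorem~\ref{th:main}.

Imaginary self-dual forms are identified with traceless hermitian endomorphisms of $S^+$, in such a way that the Weitzenb\"ock formula for a twisted Dirac operator reads
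$$
D_A^*D_A=\nabla_A^*\nabla_A+\tfrac14\mathrm{scal}+F_A^+.
$$
We write $q(\psi)$ for the traceless part of $\psi\psi^*$.

The bundle $\cH^+\to B$ of self-dual harmonic forms is pulled back from the Grassmannian of positive $3$-planes in $\Lambda\otimes\IR$, which is contractible. In particular it is oriented. A nowhere vanishing section of $\cH^+$ is \emph{standard} if it is homotopic, through such sections, to the pull-back of a nowhere vanishing section over the Grassmannian. Any two standard sections are homotopic.

For $k\in\Lambda$, let $\cB(k)$ be the space of gauge classes of triples $(z,A,\psi)$. Here $A$ is a connection on a line bundle $K\to X_z$ of class $k$, and $\psi\neq0$ is a section of $S^+\otimes K$. Choose a lift of $K$ to $\cX$, trivial if $k=0$. Coulomb gauge reduces the gauge group to the constants, so $\cB(k)$ is homotopy equivalent to an infinite-dimensional projective bundle over $B$. Thus $H^*(\cB(k))=H^*(B)[t]$, where $t$ is the hyperplane class.

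Let $h_k$ be the harmonic part of $F_A^+$. It is a section of $\cH^+$ that depends only on $k$, and $\pm h_k$ are standard when $k^2>0$. For a standard section $\nu$, the equations
\begin{equation}\label{eq:SW}
D_A\psi=0,\qquad F_A^+=q(\psi)+h_k-\nu
\end{equation}
have no solution with $\psi=0$. They define a class $[k]\in H_{2+k^2}(\cB(k))$, independent of $\nu$ (see \cite{LL}). Integrating $t^i$ along the fibres gives $\SW_i(k)\in H^{2i-k^2}(B)$.

\begin{prop}\label{prop:SW}
One has $\SW_0(0)=\pm1$. For $k\neq0$, every non-zero $\SW_i(k)$ has degree two. There is a constant $C_0>0$ such that $[k]=0$ whenever $k^2>C_0$.
\end{prop}

\begin{proof}
All the degrees $2i-k^2$ are even. In degree zero we get the ordinary invariants of the K3 surface, which are $\pm1$ for the spin structure and zero otherwise \cite{Morgan}. If $k^2>0$ we may take $\nu=h_k$. Then \eqref{eq:SW} is unperturbed, and the Weitzenb\"ock formula bounds $\|F_A^+\|_{L^2}$, hence $k^2$, in terms of the metrics alone.
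\end{proof}

We put $m:=\SW_0(0)\int_B\SW_1(0)$.

\section{Monopoles with two spinors}

\subsection{The equations}
A class $b\in H^2(\cX,\IZ)$ is \emph{admissible} if its restriction to $\Lambda$, also written $b$, satisfies $b^2>C_0$ and $b\notin2\Lambda$. Fix such a class. Let $L\to\cX$ be a hermitian line bundle of class $b$, with a connection whose curvature is harmonic on each fibre.

A \emph{configuration of level} $\ell\geq0$ over $z\in B$ consists of:
\begin{itemize}
\item a hermitian bundle $E\to X_z$ of rank two with $\det E=L|_{X_z}$ and $c_2(E)=-\ell$;
\item a unitary connection $A$ on $E$ inducing the given connection on $L$;
\item an imaginary $1$-form $a$;
\item two sections $\Psi_1,\Psi_2$ of $S^+\otimes E$.
\end{itemize}
Put $A_1:=A+a$ and $A_2:=A$. The gauge group is the product of the group of automorphisms of $E$ of determinant one and of $\mathrm{Map}(X_z,U(1))$. The second factor acts on $a$ and $\Psi_1$ only. Multiplying $\Psi_2$ by $-1$ is a gauge transformation, so scalar multiplication on $\Psi_2$ gives an action of $\IT:=U(1)/\{\pm1\}$ on gauge classes.

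Write the part of $\Psi\Psi^*$ that is traceless on $S^+$ as $q'(\Psi)+q''(\Psi)\otimes\mathrm{id}_E$, with $q'(\Psi)$ traceless on $E$. For $R>0$ consider the equations
\begin{equation}\label{eq:main}
(F_A^+)_0=q'(\Psi_1)+q'(\Psi_2),\quad d^+a=q''(\Psi_1)+Rh_b,\quad D_{A_j}\Psi_j=0\ \ (j=1,2),
\end{equation}
where the index $0$ denotes the traceless part on $E$.

\begin{lemma}\label{lem:proper}
There is a constant $c>0$ such that, pointwise,
$$
|q'(\Psi_1)+q'(\Psi_2)|^2+|q''(\Psi_1)\otimes\mathrm{id}_E|^2\geq c\,(|\Psi_1|^2+|\Psi_2|^2)^2.
$$
\end{lemma}

\begin{proof}
By homogeneity it suffices to show that the left side vanishes only at the origin. In suitable unitary bases $\Psi=\alpha\,s_1\otimes v_1+\beta\,s_2\otimes v_2$ with $\alpha,\beta\geq0$. Then $q''(\Psi)=0$ exactly when $\alpha=\beta$. In the Pauli bases, $q'(\Psi)$ is a fixed positive multiple of the matrix $\mathrm{diag}(2\alpha\beta,-2\alpha\beta,\alpha^2+\beta^2)$. Changes of bases act through $SO(3)\times SO(3)$, so $\det q'(\Psi)\leq0$ for every $\Psi$.

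If $q''(\Psi_1)=0$ and $\Psi_1\neq0$, then $-q'(\Psi_1)$ has positive determinant and cannot equal $q'(\Psi_2)$. So at a zero of the left side $\Psi_1=0$. Then $q'(\Psi_2)=0$, which forces $\Psi_2=0$.
\end{proof}

Over a fixed point $z$, the connection $A$ contributes $-2(b^2+4\ell)-12$ to the real index of the gauge-fixed equations. The form $a$ contributes $-4$, and each spinor contributes $b^2+2\ell+8$. So the index is
\begin{equation}\label{eq:index}
-4\ell\ \text{ for the full system},\qquad -b^2-6\ell-8\ \text{ for the system without }\Psi_2.
\end{equation}

\subsection{Perturbations}
Let $G_j:=(1+\nabla_{A_j}^*\nabla_{A_j})^{-1}$, acting on sections of $E$. The maximum principle and integration by parts give
\begin{equation}\label{eq:green}
\|G_js\|_{C^0}\leq\|s\|_{C^0},\qquad\|\nabla_{A_j}G_js\|_{L^2}\leq\|s\|_{L^2}.
\end{equation}
Fix countable $C^\infty$-dense sets of complex functions $f$ on $\cX$, and of sections $\sigma$, $\theta$, $\omega$ of $(S^+)^*$, $S^-$, $i\Lambda^+$ respectively. We assume that the first set contains $1$ and that the second is stable under multiplication by $i$.

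A \emph{word of type $j$} is a section of $E$ of the form
$$
\chi=G_jf_n\cdots G_jf_1G_j(\sigma\Psi_j),\qquad n\geq0.
$$
Put $\hat\chi:=\chi/\sqrt{1+|\chi|^2}$. Two words of the same type give an endomorphism $\Theta=\hat\chi'(\hat\chi'')^*$ of $E$. An \emph{elementary perturbation} is one of the following terms:
\begin{itemize}
\item $\omega\otimes(\Theta+\Theta^*)_0$, added to the first equation of \eqref{eq:main};
\item $\omega$, added to the second equation;
\item $\theta\otimes\Theta\hat\chi$, added to the $j$-th Dirac equation, with $\chi$ of type $j$ and $\Theta$ of either type.
\end{itemize}
We call $\omega$ or $\theta$ its \emph{coefficient}. Each of these terms is equivariant for the gauge group and for $\IT$, and is bounded in $C^0$ independently of the configuration. For every $n\geq1$ it is a smooth map from $W^{n,6}$ to $W^{n,6}$, in local trivializations of $\pi$, and all its derivatives are bounded on bounded sets. This follows from \eqref{eq:green} and elliptic estimates.

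Enumerate the elementary perturbations as $P_1,P_2,\dots$. By a diagonal argument, as in \cite[\S11.6]{KM}, we choose weights $C_i\geq\max(1,\sup|P_i|)$ such that $\sum\lambda_iP_i$ has the same properties whenever $\|\lambda\|:=\sum C_i|\lambda_i|<\infty$. These real sequences $\lambda$ form a separable Banach space $\cP$. From now on a \emph{solution} is a solution of \eqref{eq:main} perturbed by some $\lambda\in\cP$. The perturbation changes the linearization by a compact operator, and solutions are smooth in a suitable gauge.

For a smooth configuration, let $E_j\subset E$ be the smallest parallel subbundle such that $\Psi_j$ is a section of $S^+\otimes E_j$. Note that $A_1$ and $A_2$ have the same parallel subbundles.

\begin{lemma}\label{lem:span}
The words of type $j$ are sections of $E_j$, and finitely many of them span $E_j$ at every point.
\end{lemma}

\begin{proof}
The first assertion is clear. Let $V$ be the $L^2$-closure of the span of the sections $f\chi$, with $f$ smooth and $\chi$ of type $j$. It is stable under $G_j$ and under multiplication by functions. So the orthogonal projection $\Pi$ onto $V$ commutes with these operators.

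In particular $\Pi$ preserves smooth sections and is linear over functions, so it is a smooth bundle endomorphism. It commutes with $[\nabla^*\nabla,f]=\Delta f-2\nabla_{\mathrm{grad}f}$, so it is parallel. Since $\Pi$ fixes each $G_j(\sigma\Psi_j)$, it fixes $\sigma\Psi_j$. Hence $V=L^2(E_j)$.

The operator $G_j^2\colon L^2\to C^0$ is bounded, and $G_j^2V$ contains all smooth sections of $E_j$. So these sections are uniform limits of linear combinations of words. We conclude by compactness of $X$.
\end{proof}

\begin{defi}
A configuration is \emph{degenerate} if $\Psi_1=0$ or $\Psi_2=0$. It is \emph{abelian} if $E_1$ and $E_2$ both have rank one. It is \emph{free} in all other cases.
\end{defi}

Since $b\notin2\Lambda$ and $X$ is simply connected, the holonomy of $A$ is never scalar. So $E$ has either no parallel line subbundle or exactly two, and these are orthogonal. For an abelian configuration we have $E=K\oplus(L\otimes K^{-1})$ with $K=E_1$. Its \emph{type} is $(k,\varepsilon)$, where $k=c_1(K)$, and $\varepsilon=+1$ if $E_2=K$ and $\varepsilon=-1$ otherwise. Its level is $k^2-k\cdot b$.

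Put $k_j:=c_1(E_j)$, so that $(k_1,k_2)$ is $(k,k)$ or $(k,b-k)$. The gauge classes of type $(k,\varepsilon)$ form the space
$$
\cB(k,\varepsilon):=\cB(k_1)\times_B\cB(k_2),
$$
with hyperplane classes $t_1,t_2$. The perturbations respect the splitting of $E$. So on $\cB(k,\varepsilon)$ the equations reduce to two Dirac equations and two scalar curvature-form equations, which we call the \emph{abelian system}.

\begin{lemma}\label{lem:trans}\leavevmode
\begin{enumerate}
\item The gauge group acts freely on non-degenerate configurations. The group $\IT$ fixes the abelian classes and acts freely on the free classes.
\item At a smooth free configuration, finitely many elementary perturbations, with their coefficients replaced by arbitrary smooth ones, give all smooth sections of the target of \eqref{eq:main}. The same holds for the abelian system at an abelian configuration, and for the system without $\Psi_2$ when $\Psi_2=0$ and $E_1=E$.
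\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that a gauge transformation $(g,u)$, followed by multiplication of $\Psi_2$ by $\zeta$, fixes a non-degenerate configuration. Then $g$ is parallel and $u$ is constant. Moreover $g=u^{-1}$ on $E_1$ and $g=\zeta^{-1}$ on $E_2$. If $\zeta=1$, then $\det g=1$ gives $g=1$ and $u=1$. If some $E_j$ is $E$, then $g=\pm1$ and $\zeta=\pm1$. In the abelian case every $\zeta$ occurs.

(2) If some $E_j$ is $E$, the endomorphisms $\Theta$ span $\End E$ pointwise by Lemma~\ref{lem:span}. If $\Psi_j\neq0$, the words of type $j$ have no common zero. This gives the first and third cases. In the abelian case, the $\Theta$ of type $j$ span $\End E_j$ pointwise, which suffices.
\end{proof}

In each of the three cases the derivative with respect to $\lambda$ therefore has dense image. The linearization is Fredholm modulo gauge, so the universal equations over $\cP$ are transverse and the Sard--Smale theorem applies.

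\subsection{Compactness}
Let $Q\subset\cP$ be a finite-dimensional affine subspace, possibly a point. Let $Y_Q$ be the set of pairs formed by $\lambda\in Q$ and a gauge class of solutions for $\lambda$, of any level $\ell\geq0$. As in \cite{Sed}, we do not record where energy is lost. This matters here: by \eqref{eq:index}, recording the bubble points would give all strata the same dimension.

\begin{prop}\label{prop:compact}
The set $Y_Q$ has a metrizable topology with the following properties.
\begin{enumerate}
\item The map $Y_Q\to Q$ is proper. The action of $\IT$ and the functions $\|\Psi_j\|_{L^2}$ are continuous.
\item Over a bounded subset of $Q$, the level, $\|F_{A_j}^+\|_{C^0}$ and $\|F_{A_j}\|_{L^2}$ are bounded.
\item The solutions of level at least $\ell$ form a closed subset, and those of level $\ell$ carry their usual topology.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Bounds.} Put $\Psi=(\Psi_1,\Psi_2)$. Pair the Weitzenb\"ock formulas with $|\Psi|^{2n}\Psi_j$, add, and integrate by parts. The curvature terms give the left side of Lemma~\ref{lem:proper}, up to $O(|\Psi|^2)$, and $D_{A_j}\Psi_j$ is bounded in $C^0$. We obtain
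$$
\int|\Psi|^{2n}\bigl(|\nabla\Psi|^2+|\Psi|^4\bigr)\leq C(n+1)^2\int|\Psi|^{2n}\bigl(1+|\Psi|^2\bigr)\qquad(n\geq0).
$$
The case $n=0$ bounds $\|\Psi\|_{L^4}$ and $\|\nabla\Psi\|_{L^2}$. Kato's inequality and Moser iteration then bound $\|\Psi\|_{C^0}$. Assertion (2) follows from the equations and the Chern--Weil formula.

\emph{Limits.} Take a sequence of solutions of fixed level for which $z$ and $\lambda$ converge. We use Uhlenbeck's Coulomb gauges \cite{U1} and the ellipticity of $d^*\oplus d^+$ and of the Dirac operator. A subsequence converges modulo gauge, weakly in $W^{1,6}_{\mathrm{loc}}$ and so locally uniformly, away from a finite set. The limit connection has curvature in $L^2$, so it extends over that set as a $W^{1,2}$ connection \cite{U2}. As $F^+$ is bounded, the extension is $W^{1,6}$ in Coulomb gauge. The limit spinors are bounded and have bounded Dirac derivative, so they extend as $W^{1,6}$ sections.

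By \eqref{eq:green} and interior estimates, each word subconverges locally uniformly to a bounded section of finite energy. This section satisfies the defining second-order equation of the word away from the finite set. Points have zero capacity, so the equation holds weakly on $X$. By induction on the length of the word, the section is the corresponding word of the limit configuration.

Hence the perturbation terms converge locally uniformly. The convergence is then strong in $W^{1,6}_{\mathrm{loc}}$, and the limit is a solution. Since $F^+$ does not concentrate, the energy lost at each point is $8\pi^2$ times a positive integer, and the level rises by the sum of these integers. If no energy is lost, the convergence is smooth on $X$.

\emph{Topology.} As in \cite[\S4.4]{DK} and \cite{FL1}, the solutions of level $\ell$ together with unordered $\ell$-tuples of points now form a metrizable space, proper over $Q$. We give $Y_Q$ the quotient topology. Two solutions that are gauge equivalent away from a finite set are gauge equivalent, because the equivalence has bounded derivative and so extends. Thus the equivalence relation is closed, and the quotient is metrizable. Assertions (1) and (3) follow from the description of limits.
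\end{proof}

\subsection{Abelian solutions}

\begin{prop}\label{prop:abelian}
For $R$ large enough and $\|\lambda\|\leq1$ the following hold.
\begin{enumerate}
\item No solution has $\Psi_1=0$, and none has $\Psi_2=0$ and $\rank E_1=1$.
\item The class defined by the abelian system in $H_*(\cB(k,\varepsilon))$ is zero unless $(k,\varepsilon)=(0,+1)$.
\item For $(k,\varepsilon)=(0,+1)$ this class, suitably oriented, has degree one over $B$, and both $t_1$ and $t_2$ take the value $m$ on it.
\end{enumerate}
\end{prop}

\begin{proof}
Norms are $L^2$ norms, and constants do not depend on $R$. Put $\eta:=Rh_b$, so that $\|\eta\|\geq cR$ on every fibre. The form $d^+a$ is orthogonal to $\eta$. So the second equation excludes $\Psi_1=0$ for large $R$.

Consider a solution with $\rank E_1=1$ and $\rank E_2\leq1$. If $\Psi_2=0$, treat it as being of type $(k,+1)$. Let $F_j$ be the self-dual curvature of $A_j$ on the line carrying $\Psi_j$. Put $q_j:=q(\Psi_j)$ and $w:=q_1+\varepsilon q_2$. Up to the bounded perturbation terms, the curvature equations are
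\begin{equation}\label{eq:ab}
d^+a=\tfrac12q_1+\eta,\qquad F_1=d^+a+\tfrac12(h_b+w),\qquad F_2=\tfrac12(h_b+\varepsilon w).
\end{equation}
The Weitzenb\"ock formula gives $\langle F_1,q_1\rangle+\langle F_2,q_2\rangle\leq C(1+\|q_1\|+\|q_2\|)$. Substituting \eqref{eq:ab} and using $\langle d^+a,\eta\rangle=0$, we get
$$
2\|d^+a\|^2+\tfrac12\|w\|^2\leq C\bigl(R+\|d^+a\|+\|w\|\bigr).
$$
So $d^+a$, $w$, $F_1$ and $F_2$ are $O(\sqrt R)$, and $q_2=2\varepsilon\eta+O(\sqrt R)$. This proves (1). It follows that each abelian system has a compact moduli space, so it defines a homology class, and this class does not depend on $\lambda$.

Suppose that a solution of type $(k,\varepsilon)$ exists. The self-dual part of $k$ on that fibre is $O(\sqrt R)$. Since $k^2\geq k\cdot b$, the same bound holds for its anti-self-dual part. By compactness of $B$ we have $h_{k_j}=O(\sqrt R)$ on all fibres. This bound is also trivially true for the type $(0,+1)$.

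For $\lambda=0$, we can rewrite \eqref{eq:ab} as
$$
\begin{pmatrix}F_1-h_{k_1}\\F_2-h_{k_2}\end{pmatrix}
=\Gamma\begin{pmatrix}q_1-\nu_1\\q_2-\nu_2\end{pmatrix},\qquad
\Gamma=\begin{pmatrix}1&\varepsilon/2\\\varepsilon/2&1/2\end{pmatrix}.
$$
Here $\nu_1=-2\eta+O(\sqrt R)$ and $\nu_2=2\varepsilon\eta+O(\sqrt R)$ are sections of $\cH^+$, and they are standard for large $R$. Deform $\Gamma$ to the identity through positive definite matrices. Positivity preserves the a priori estimates. The harmonic part of $q_j$ stays equal to $\nu_j$, so no spinor vanishes identically. At the end we have two independent copies of \eqref{eq:SW}.

Up to an overall sign, the class therefore takes on $\alpha\,t_1^{i}t_2^{j}$, with $\alpha\in H^*(B)$, the value
$$
\int_B\alpha\,\SW_i(k_1)\SW_j(k_2).
$$
By Proposition~\ref{prop:SW} this is zero if $k_1$ and $k_2$ are both non-zero, because $H^4(B)=0$. It is also zero if one of them is $b$. The only remaining case is $k_1=k_2=0$, where the formula gives (3).
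\end{proof}

\section{The ends of the moduli space}\label{s:ends}

Fix $R$ as in Proposition~\ref{prop:abelian}. Choose $\lambda$ with $\|\lambda\|<1$ that is regular, at all levels, for the three systems of Lemma~\ref{lem:trans}. By \eqref{eq:index} and Proposition~\ref{prop:abelian}(1), there are no degenerate solutions and no free solutions of positive level. So the compact space $Y_{\{\lambda\}}$ is the disjoint union of:
\begin{itemize}
\item a surface $\cM$ of free solutions of level zero;
\item finitely many closed oriented manifolds $M(k,\varepsilon)$ of abelian solutions.
\end{itemize}

The determinant line at level zero is orientable over each point of $B$ by \cite{Don}. Along a family of split connections on $\IC\oplus L$ it is oriented by $\cH^+$, since the remaining operators are complex. Hence it is oriented globally, and $\cM/\IT$ is an oriented $1$-manifold.

The Borel--Moore boundary of $[\cM/\IT]$ has a component in each $H_0(M(k,\varepsilon))$. Let $n(k,\varepsilon)$ be its degree. Since $Y_{\{\lambda\}}/\IT$ is compact,
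\begin{equation}\label{eq:sum}
\sum_{k,\varepsilon}n(k,\varepsilon)=0.
\end{equation}

\subsection{Null-homologous components}
Let $M=M(k,\varepsilon)$ with $(k,\varepsilon)\neq(0,+1)$. For a finite-dimensional affine subspace $Q$ containing $\lambda$, let $Z\subset Y_Q$ be the set of solutions of type $(k,\varepsilon)$ at which the abelian system, with parameters in $Q$, is transverse. It is an oriented manifold, and $M$ is the regular fibre of $Z\to Q$ over $\lambda$.

\begin{lemma}\label{lem:Q}
One can choose $Q$ such that $[M]=0$ in $H_*(Z)$, and such that the equations with parameters in $Q$ are transverse at all free solutions.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:abelian}(2), there is a finite complex $W\supset M$ in which $[M]=0$, and a map $\gamma\colon W\to\cB(k,\varepsilon)$ extending the inclusion. By smoothing, we may assume that $\gamma$ is a continuous family of smooth configurations.

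The pointwise spanning in Lemma~\ref{lem:trans}(2) is an open condition, so one finite list of elementary perturbations works on all of $W$. At each $\gamma(x)$, take the coefficients of least pointwise norm that cancel the error in the equations for $\lambda$. They are gauge invariant, depend continuously on $x$, and vanish for $x\in M$. Extend them from the fibre to $\cX$, using local trivializations and a partition of unity. We obtain perturbations $P(x)$, zero on $M$, such that $\gamma(x)$ solves the equations perturbed by $\lambda+P(x)$.

By compactness of $W$, finitely many elementary perturbations span all the cokernels of the abelian system along this family. Call their span $V_0$. Using a partition of unity on $W$, approximate $P(x)$ uniformly by a family with values in a finite span $V\supset V_0$ of elementary perturbations, still zero on $M$. The linearizations, enlarged by $V_0$, have a continuous family of right inverses. So the implicit function theorem corrects the approximate solutions to exact ones, without moving $M$. For $Q=\lambda+V$ this is a map $W\to Z$ extending the inclusion of $M$.

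By the same theorem, such a map persists when a basis $v_1,\dots,v_d$ of $V$ is moved slightly in $\cP$. For $s\in\IR^d\setminus\{0\}$, the map $(v_i)\mapsto\lambda+\sum s_iv_i$ is a submersion onto $\cP$. So a generic basis gives transversality at all free solutions over $Q\setminus\{\lambda\}$. Over $\lambda$ it holds already.
\end{proof}

\begin{prop}\label{prop:null}
If $(k,\varepsilon)\neq(0,+1)$, then $n(k,\varepsilon)=0$.
\end{prop}

\begin{proof}
Take $Q$ as in Lemma~\ref{lem:Q}, of dimension $d$, and let $Y^{\mathrm{fr}}\subset Y_Q$ be the set of free solutions.

We first check that $Y^{\mathrm{fr}}$ and $U:=Z\cup Y^{\mathrm{fr}}$ are open in $Y_Q$. Degenerate solutions form a closed set. By Proposition~\ref{prop:compact}(2), only finitely many abelian types occur over a bounded subset of $Q$. Abelian connections with bounded $F^+$ do not bubble. So a limit of solutions of one type is of that type or is degenerate. Finally, transversality is an open condition. This proves the claim.

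The part of $Y^{\mathrm{fr}}/\IT$ of level $\ell$ is a manifold of dimension $d+1-4\ell$. The part of level zero is open and oriented, and its complement has dimension at most $d-3$. So its fundamental class extends uniquely to a class in $H^{BM}_{d+1}(Y^{\mathrm{fr}}/\IT)$. Let $\xi\in H_d^{BM}(Z)$ be the boundary of this class for the pair $(U/\IT,Z)$.

Let $v$ generate $H^d(Q,Q\setminus\{\lambda\})$. Cap product with the pull-back of $v$ maps the Borel--Moore homology of a space over $Q$ to that of its fibre over $\lambda$, and it commutes with boundary maps up to sign (see \cite[Chapter~V]{Bredon}). It sends the fundamental class above to $\pm[\cM/\IT]$, because this fibre is regular and lies in level zero. Hence
$$
n(k,\varepsilon)=\pm\langle v_Z,\xi\rangle,
$$
where $v_Z\in H_c^d(Z)$ is the pull-back of $v$. The class $v_Z$ is Poincar\'e dual to $[M]$, which is zero in $H_*(Z)$.
\end{proof}

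\subsection{The remaining component}
Put $r:=2+b^2/2$.

\begin{prop}\label{prop:top}
One has $\pm n(0,+1)=2rm-\frac14\int_\cX b\,y$.
\end{prop}

\begin{proof}
The surface $M=M(0,+1)$ has level zero, so no bubbling occurs near it. On $M$ we have $E=\IC\oplus L$, with both spinors in the first summand.

The constant gauge transformation $(\mathrm{diag}(\zeta,\zeta^{-1}),u)$ acts on $\Psi_1$ by $\zeta u$ and on $\Psi_2$ by $\zeta$. These characters define line bundles $\cO_1,\cO_2$ on $M$ of classes $t_1,t_2$. The normal directions are the $L$-valued $1$-forms and the $L$-components of the two spinors. Their characters are $\zeta^{-2}$, $\zeta^{-1}u$ and $\zeta^{-1}$, and $\IT$ acts on all three with weight one.

Let $I$ and $J$ be the index bundles on $B$ of the Dirac operators twisted by $L$ and by $S^+\otimes L$. The operator $d^*\oplus d^+$ on $L$-valued forms has the symbol of the adjoint of the second one. Discarding compact terms, the normal part of the linearization has index bundle
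$$
N=\cO_2^{-2}\otimes\bigl(I\otimes(\cO_1+\cO_2)-J\bigr).
$$
Since $\ch S^+=2+y/4+\cdots$, the families index theorem gives
$$
\rank I=r,\qquad\rank J=2r,\qquad c_1(J)-2c_1(I)=\tfrac14\pi_*(b\,y).
$$
So $N$ has rank zero and $c_1(N)=r(t_1+t_2)-\frac14\pi_*(b\,y)$.

We now use the usual finite-dimensional model near a top-level fixed locus (compare \cite{FL2}). As $M$ is regular for the abelian system, all cokernels have weight one. Choose a complex bundle $N_1$ of weight one spanning them, and extend it equivariantly near $M$. The configurations solving the equations modulo $N_1$ form a $\IT$-manifold with fixed set $M$ and normal bundle $N_0$, where $N=N_0-N_1$. The moduli space is the zero set of an equivariant section of $N_1$, transverse away from $M$.

Up to sign, $n(0,+1)$ is therefore the Euler number of $N_1\otimes\cO(1)$ on $\IP(N_0)$. The sign is the same on all components of $M$, because $\cB(0,+1)$ is connected. As $N_0$ and $N_1$ have equal ranks, this Euler number is $-\int_Mc_1(N)$. We conclude by Proposition~\ref{prop:abelian}(3).
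\end{proof}

\begin{theorem}\label{th:main}
Let $\cX\to B$ be a smooth marked K3 bundle over a closed oriented surface. Then $p_1+2e=0$ in $H^4(\cX,\IQ)$.
\end{theorem}

\begin{proof}
The vertical class $w_2$ vanishes on the fibre, so it comes from $B$. It disappears after base change by a map of degree two from another surface, and this base change is injective on $H^4(\cX)$. So we may assume that we are in the setting of \S\ref{ss:SW}.

By \eqref{eq:sum} and Propositions~\ref{prop:null} and~\ref{prop:top},
$$
\int_\cX b\,y=8m\,(2+b^2/2)
$$
for every admissible $b$, where $m$ does not depend on $b$. The class $-b$ is also admissible. The left side is odd in $b$ and the right side is even, so both vanish.

If $b$ is admissible and $c\in H^2(\cX,\IZ)$, then $(2j+1)b+2c$ is admissible for large $j$. Hence admissible classes span $H^2(\cX)$, and $y=0$ by Poincar\'e duality.
\end{proof}

\section{K3 bundles over the sphere}

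\subsection{Two invariants}
Let $\cX\to S^2$ be the topological bundle clutched by a loop in $\Homeo(X)$, and let $u\in H^2(\cX)$ be dual to the fibre. A linear choice of lifts $h\mapsto\tilde h$ from $H$ to $H^2(\cX)$ gives
$$
\mu(h,h',h''):=\int_\cX\tilde h\,\tilde h'\,\tilde h'',\qquad p(h):=\int_\cX p_1(\cX)\,\tilde h.
$$
Let $(h_i)$ and $(h^i)$ be dual bases of $H$. The \emph{trace} of $\mu$ is the linear form $\sum_i\mu(\cdot,h_i,h^i)$. Replacing $\tilde h$ by $\tilde h+l(h)u$ adds $24\,l$ to the trace. So exactly one choice of lifts makes $\mu$ trace-free, and we always make this choice.

Let $\cC$ be the space of trace-free symmetric trilinear forms on $H$; it has dimension $2002$. Characteristic numbers are additive under fibre sum, so we get a homomorphism
$$
(\mu,p)\colon\pi_1\Homeo(X)\otimes\IQ\longrightarrow\cC\oplus H^*.
$$

\begin{lemma}\label{lem:p}
If the bundle is smooth, then $p=0$.
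\end{lemma}

\begin{proof}
Choose $\varpi\in H^4(\cX)$ of degree one on the fibre. Adding a class $u\tilde h$, we may assume that $\varpi\,\tilde h_i=0$ for all $i$. The bases $(1,\tilde h_i,\varpi)$ and $(\varpi,\tilde h^i,1)$ are then dual for the pairing $\pi_*(\alpha\beta)$.

The class $e$ is the restriction to the diagonal of the class of the diagonal in $\cX\times_{S^2}\cX$. So $e=2\varpi+\sum_i\tilde h_i\tilde h^i$. It follows that $\int_\cX e\,\tilde h$ is the trace of $\mu$ at $h$, which is zero. Since $p_1(\cX)$ equals the vertical class $p_1$, Theorem~\ref{th:main} gives $p=0$.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:flop}
(Smooth bundles.) The following construction is classical (see \cite{Atiyah,Kron,Smirnov}). Let $C$ be a smooth rational curve of class $\delta$ on a complex K3 surface. Take a deformation $\cY$ over a closed disc in which $C$ has normal bundle $\cO(-1)^{\oplus2}$, and let $\cY^+$ be its flop. Gluing $\cY$ to $\cY^+$ along their common boundary gives a smooth K3 bundle over $S^2$.

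Every $h\in H$ extends to both halves, and the extensions agree away from the flopped curves. With these classes, the total space is bordant to the union of the tubular neighbourhoods of the two curves. This union is the quotient of $S^7$ by the circle action with weights $(1,1,-1,-1)$. It is diffeomorphic to $\IC\IP^3$, with $C$ as a line. So the cubic form is $\pm(h\cdot\delta)^3$ for these lifts. It is not divisible by $h^2$, so its trace-free part $\mu$ is non-zero.
\end{example}

For the second example we need the following result of Perron and Quinn.

\begin{theorem}[\cite{Perron,Quinn,GGHKP}]\label{th:PQ}
A topological pseudo-isotopy of a closed simply connected $4$-manifold is isotopic, relative to the boundary, to a level-preserving one.
\end{theorem}

\begin{example}\label{ex:surgery}
(Topological bundles.) We use topological surgery in dimension six \cite{KS}. The normal invariants of $X\times D^2$ relative to the boundary are rationally $H^4(X\times D^2,\partial)\cong H$, and they are detected by the change in $p_1$. The surgery obstruction lies in $L_6(\IZ)=\IZ/2$. So a non-zero multiple of any $c\in H$ is realized by a homotopy equivalence $W\to X\times D^2$ that is a homeomorphism on the boundary. The closed manifold $W\cup(X\times D^2)$ has the cohomology ring of $X\times S^2$, and its Pontryagin class is $p_1(X)+j\,uc$ with $j\neq0$.

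Regard $W$ as an $h$-cobordism, relative to the boundary, from $X\times[0,1]$ to itself. By the $h$-cobordism theorem it is the mapping cylinder of a homeomorphism of $X\times[0,1]$ that is the identity on the boundary. By Theorem~\ref{th:PQ} we may take this homeomorphism to be a loop in $\Homeo(X)$. The bundle clutched by this loop has total space $W\cup(X\times D^2)$, with the obvious fibres in the second piece. It has $\mu=0$ and $p(h)=j\,(c\cdot h)$.
\end{example}

\subsection{Existence of bundles with given invariants}

\begin{theorem}\label{th:class}
The map $(\mu,p)$ sends $\pi_1\Homeo(X)\otimes\IQ$ onto $\cC\oplus H^*$, and it sends $\pi_1\Diff(X)\otimes\IQ$ onto $\cC\oplus0$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:p} and Example~\ref{ex:flop}, the image of $\pi_1\Diff(X)\otimes\IQ$ is a non-zero subspace of $\cC$. It is stable under $\Diff(X)$, acting by conjugation. As a consequence of the global Torelli theorem, the image of $\Diff(X)$ in $O(\Lambda)$ has index at most two \cite{Borcea}. By the Borel density theorem its Zariski closure contains $SO(H)$, which acts irreducibly on $\cC$. This proves the second assertion. Example~\ref{ex:surgery} supplies the summand $H^*$ in the first.
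\end{proof}

\begin{cor}\label{cor:coker}
The cokernel of $\pi_1\Diff(X)\to\pi_1\Homeo(X)$ has rank at least $22$. In particular, there are topological K3 bundles over $S^2$ that remain non-smoothable as bundles after pull-back by every self-map of $S^2$ of non-zero degree.
\end{cor}

\begin{proof}
The map $p$ factors through the cokernel and is rationally onto $H^*$.
\end{proof}

\section{Tautological classes}

For $c\in\IQ[e,p_1]$ put $\kappa_c:=\pi_*(c)$. For the universal bundle these classes generate the \emph{tautological ring} $R^*(X)\subset H^*(B\Diff(X))$. The Krull dimension of such rings is studied by Randal-Williams in \cite{RW}.

\begin{prop}\label{prop:taut}
For a smooth marked K3 bundle over any CW complex $B$, one has $p_1+2e=\pi^*y_0$ with $y_0=-\frac1{32}\kappa_{e^2}$. Every class $\kappa_c$ is a polynomial in $y_0$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:LH}, $y=\pi^*y_0+\sum_i\pi^*(y_i)\,\tilde h_i$ with $y_0\in H^4(B)$ and $y_i\in H^2(B)$. By Theorem~\ref{th:main}, each $y_i$ vanishes on every closed oriented surface mapping to $B$. So $y_i=0$.

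Substitute $p_1=\pi^*y_0-2e$ and $p_2=e^2$ in the Hirzebruch class $L_j$. Up to sign, the coefficient of $e^j$ is that of $x^{2j}$ in $(x/\tanh x)^2$. For $j\geq2$ this is $-(2j-1)2^{2j}B_{2j}/(2j)!$, where $B_{2j}$ is the Bernoulli number, so it is non-zero. The monodromy is trivial, so the families signature theorem gives $\pi_*L_j=0$ for $j\geq2$. By induction, every $\kappa_{e^j}$ is a polynomial in $y_0$, and hence so is every $\kappa_c$. For $j=2$ the relation is $3\kappa_{e^2}+96y_0=0$.
\end{proof}

\begin{cor}\label{cor:krull}
Modulo a nilpotent ideal, $R^*(X)$ is generated by $\kappa_{e^2}$. In particular its Krull dimension is at most one.
\end{cor}

\begin{proof}
Let $\mathcal T$ be the kernel of $\Diff(X)\to O(\Lambda)$. The image is an arithmetic group, so it has finite rational cohomological dimension. By the multiplicativity of the Serre filtration, the kernel of $H^*(B\Diff(X))\to H^*(B\mathcal T)$ is a nilpotent ideal. Now apply Proposition~\ref{prop:taut} to $B\mathcal T$.
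\end{proof}

\end{document}
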